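# New Spin(7) and G₂ cones from deformations of circle actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $b\ge1$ we construct infinitely many closed simply connected proper nearly parallel $G_2$-manifolds with $b_2=b$ whose connected isometry group is a 3-torus. We show that a positive proportion of all Eschenburg spaces carry proper nearly parallel $G_2$-structures of positive sectional curvature. We also construct the $G_2$ cones over $\mathbb{CP}^3[p,p,q,q]$ predicted by Acharya and Witten, for all $p/q$ sufficiently close to 1.

## 1. Introduction

By Bär's classification [Bä], real Killing spinors give two exceptional Einstein geometries: nearly Kähler structures in dimension 6 and nearly parallel $G_2$-structures in dimension 7. On a closed simply connected 7-manifold, such a structure is *proper* if its space of Killing spinors is one-dimensional. Equivalently, its cone has holonomy exactly $\mathrm{Spin}(7)$.

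To our knowledge, the following is the complete list of previously known closed simply connected proper examples.

- The homogeneous structures on the Aloff–Wallach spaces and on the Berger space [FKMS].
- The squashed metrics of 3-Sasakian 7-manifolds [GS, FKMS].
- One $SO(4)$-invariant structure on the Berger space, found in 2026 by Salamon and Singhal with a computer-assisted proof [SS].

In each case the isometry algebra contains $\mathfrak{su}(2)$.

Deformation theory has been a natural place to look for more. Van Coevering [vC] found infinitesimal deformations of toric 3-Sasakian 7-manifolds that preserve exactly one Killing spinor, and left their integrability open. For several proper examples, deformations are absent or obstructed [AS, NS1].

We deform the manifold along with the structure. We write a known example as $P/S^1$ and move the circle inside a larger torus acting on $P$. Infinitesimal rigidity then implies that the Killing spinor persists on the new quotients.

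**Theorem A.** *For every $b\ge1$ there are infinitely many pairwise non-homotopy-equivalent closed simply connected 7-manifolds with $b_2=b$, each carrying a proper nearly parallel $G_2$-structure whose isometry group has identity component $T^3$.*

None of these structures is on the list above.

For the next result, let
$$\Lambda=\{(k,l)\in\mathbb Z^3\times\mathbb Z^3:\textstyle\sum k_i=\sum l_i\}/\mathbb Z(1,1,1;1,1,1),\qquad Q(k)=\sum_{i<j}(k_i-k_j)^2 .$$
When the circle action $A\mapsto \operatorname{diag}(u^{k_i})A\operatorname{diag}(u^{-l_i})$ on $SU(3)$ is free, its quotient is the *Eschenburg space* $E_{k,l}$.

**Theorem B.** *There is $\delta>0$ such that every Eschenburg space with*
$$Q(k)+(l_1-l_2)^2<\delta\,Q(l)$$
*carries a proper nearly parallel $G_2$-structure whose Einstein metric has positive sectional curvature. If the $k_i$ are distinct and $l_1\ne l_2$, its isometry group has identity component $T^3$.*

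*These spaces form a subset of positive lower density in $\Lambda$. Apart from a subset of density zero, they are not diffeomorphic to any Aloff–Wallach space or toric 3-Sasakian manifold.*

In this range, Einstein metrics were known for $k=0$ (Aloff–Wallach spaces) and for $l_1=l_2$ (3-Sasakian spaces). See [D] for positive curvature on the latter.

Motivated by chiral fermions in M-theory, Atiyah–Witten [AtW] and Acharya–Witten [AcW] predicted $G_2$ cone metrics over the weighted projective spaces $\mathbb{CP}^3[p,p,q,q]$. The case $p=q=1$ is the Bryant–Salamon cone, which is studied in [ABS] with a view to other weights. We know of no earlier existence result with $p\neq q$.

**Theorem C.** *There is $\delta>0$ with the following property. Let $w_1,\dots,w_4$ be positive integers without a common factor, with $w_1+w_2=w_3+w_4$ and $\max w_i<(1+\delta)\min w_i$. Then the orbifold $\mathbb{CP}^3[w_1,\dots,w_4]$ has a nearly Kähler structure whose cone has holonomy $G_2$. For $w=(p,q,p,q)$, the structure can be chosen $U(2)$-invariant.*

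In particular, the Acharya–Witten cone exists for $(p,q)=(N,N+1)$ and all large $N$.

The constants $\delta$ are not made explicit. We do not treat arbitrary $p/q$, and we do not decide van Coevering's integrability question on a fixed manifold.

The proofs use Swann's twist [Sw], Hitchin's variational principles [H], and a Kuranishi-type argument. The rigidity inputs are theorems of Nagy–Semmelmann and Moroianu–Semmelmann, stated in §4, and a spectral result for toric self-dual Einstein orbifolds, proved in §5.

## 2. The equations and their linearisation

Let $M$ be closed, connected and oriented, of dimension $n\in\{6,7\}$. We treat both dimensions together.

**Dimension 7.** A *structure* is a positive 3-form $s=\varphi$, with dual 4-form $\psi=\Theta(\varphi)$. Put $V=\Lambda^3$, $V'=\Lambda^4$, and
$$E(s)=\alpha=d\varphi-4\psi,\qquad [\dot\varphi,\alpha]=\int\dot\varphi\wedge\alpha .$$

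**Dimension 6.** A stable 3-form $\tau$ of complex type determines an almost complex structure and a $(3,0)$-form $\Omega=\rho+i\tau$. A *structure* is an $SU(3)$-structure $s=(\omega,\tau)$. Thus $\omega$ is positive and
$$\omega\wedge\rho=0,\qquad 3\rho\wedge\tau-2\omega^3=0. \tag{1}$$
Put $V=\Lambda^2\oplus\Lambda^3$, $V'=\Lambda^3\oplus\Lambda^4$, and
$$E(s)=(\alpha,\beta)=(d\omega-3\rho,\ d\tau+2\omega^2),\qquad [(\dot\omega,\dot\tau),(\alpha,\beta)]=\int\alpha\wedge\dot\tau-\dot\omega\wedge\beta .$$
Here $E$ is defined even when (1) fails.

The equation $E(s)=0$ says that $s$ is nearly parallel, respectively nearly Kähler. With respect to the pairing $[\,,]$, the map $E$ is the gradient of Hitchin's functional
$$\int\tfrac12\varphi\wedge d\varphi-12\,\mathrm{vol}_\varphi,\qquad\text{respectively}\qquad\int d\omega\wedge\tau-\tfrac32\rho\wedge\tau-\tfrac23\omega^3 .$$

Set $\chi=d\alpha$. This equals $-4d\psi$, respectively $-3d\rho$. Therefore
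$$\mathcal T(s)=(E(s),\chi)$$
is a first-order operator, with values in $Y=V'\oplus\Lambda^{n-2}$.

For every structure $s$, the section $y=\mathcal T(s)$ satisfies
$$\mathcal C_sy=0,\qquad \mathcal B_sy=0. \tag{2}$$
The differential operator $\mathcal C_s$ has components $d\alpha-\chi$, $d\chi$ and, if $n=6$, also $d\beta-4\omega\wedge\alpha$. The bundle map $\mathcal B_s$ has the following components, where $X$ ranges over $TM$:
$$\begin{aligned}
n=7:&\quad \iota_X\varphi\wedge\chi-4\,\iota_X\psi\wedge\alpha;\\
n=6:&\quad \iota_X\tau\wedge\chi-3\,\iota_X\rho\wedge\beta,\qquad \alpha\wedge\tau+\omega\wedge\beta,\qquad 3\alpha\wedge\rho-\omega\wedge\chi .
\end{aligned}$$

The first identity in (2) follows from $d^2=0$. For $n=7$, the second reduces to $\iota_X\varphi\wedge d\psi+\iota_X\psi\wedge d\varphi=0$. This follows by integration by parts from $\int(d\iota_X\varphi+\iota_Xd\varphi)\wedge\psi=0$, which expresses diffeomorphism invariance of volume for compactly supported $X$. For $n=6$, it follows from $\iota_X\Omega\wedge d\Omega=0$ and $\iota_X\Omega\wedge\omega^2=0$, which hold by type, together with (1) and $d(\omega\wedge\Omega)=0$.

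Now fix a solution $s_0$, and write $\mathcal B,\mathcal C$ for the operators at $s_0$. We use the following notation.

- $V_0\subset V$ is the bundle of infinitesimal variations of structures. It has rank 35 if $n=7$ and rank 28 if $n=6$.
- $L:\Gamma(V)\to\Gamma(V')$ is the linearisation of $E$. Since it is a Hessian, $[\eta,L\gamma]=[\gamma,L\eta]$.
- $\mathcal L:\Gamma(V_0)\to\Gamma(Y)$ is the linearisation of $\mathcal T$.
- $\mathcal AX$ is the Lie derivative of $s_0$ along $X$.

Put $W=\ker\mathcal B$. Diffeomorphism invariance and (2) give a complex
$$0\to\Gamma(TM)\xrightarrow{\ \mathcal A\ }\Gamma(V_0)\xrightarrow{\ \mathcal L\ }\Gamma(W)\xrightarrow{\ \mathcal C\ }\cdots \tag{3}$$
It is analogous to Goto's complexes for torsion-free structures [Go].

**Lemma 1.** *$W$ is a subbundle, and the symbol sequence of (3) is exact at $TM$, $V_0$ and $W$.*

*Proof.* Fix a unit covector $\xi$. The kernel $Y_\xi\subset Y$ of the symbol of $\mathcal C$ consists of the tuples divisible by $\xi$. It has dimension $20+15=35$ if $n=7$, and $10+10+10=30$ if $n=6$.

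We first show that the 7, respectively 8, components of $\mathcal B$ are independent on $Y_\xi$.

For $n=7$, a linear relation tested with $\alpha=0$ gives $\xi\wedge\iota_X\varphi=0$. This forces $X=0$, since otherwise $\iota_X\varphi$ has rank 6.

For $n=6$, take a relation with coefficients $X,a,a'$. Testing with $\beta=\chi=0$ gives $\xi\wedge(a\tau+3a'\rho)=0$, so $a=a'=0$. Testing with $\alpha=\beta=0$ then gives $\xi\wedge\iota_X\tau=0$. This forces $X=0$, since otherwise $\iota_X\tau$ has rank 4.

Hence $\mathcal B$ has constant rank, and
$$\dim(W\cap Y_\xi)=\operatorname{rank}V_0-n .$$
The same observations show that the symbol $X\mapsto\xi\wedge\iota_Xs_0$ of $\mathcal A$ is injective. It remains to prove that the symbol of $\mathcal L$ has kernel of dimension at most $n$.

For $n=7$, this kernel is defined by $\xi\wedge\dot\varphi=0=\xi\wedge\dot\psi$. The first condition defines a 15-dimensional space. Write $\varphi=\xi\wedge\omega+\rho$ and $\psi=\frac12\omega^2-\xi\wedge\tau$, using the $SU(3)$-structure on $\xi^\perp$. If $\mu$ is a primitive $(1,1)$-form on $\xi^\perp$, then $\dot\varphi=\xi\wedge\mu$ gives $\dot\psi=\omega\wedge\mu$. So $\dot\varphi\mapsto\xi\wedge\dot\psi$ is injective on an 8-dimensional subspace, and the kernel has dimension at most 7.

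For $n=6$, suppose $\xi\wedge\dot\omega=0=\xi\wedge\dot\Omega$, where $\dot\Omega\in\Lambda^{3,0}\oplus\Lambda^{2,1}$. Then $\xi^{0,1}\wedge\dot\Omega^{2,1}=0$, so $\dot\Omega^{2,1}=\xi^{0,1}\wedge\iota_X\Omega$ for a real vector $X$. Subtract $\xi\wedge\iota_Xs_0$. Now $\dot\Omega$ is a multiple of $\Omega$ annihilated by $\xi\wedge$, so it vanishes. By (1), $\dot\omega$ is then primitive of type $(1,1)$. Being divisible by $\xi$, it is a multiple of $\xi\wedge J\xi$, and hence zero. ∎

Let a compact group $G$ preserve $s_0$. Call a finite-dimensional space $\mathcal K$ of smooth $G$-invariant elements of $\ker\mathcal L$ a *deformation space* if every smooth $G$-invariant element of $\ker\mathcal L$ lies in $\mathcal K+\operatorname{im}\mathcal A$. The next lemma says that $\mathcal K$ detects all invariant obstructions.

**Lemma 2.** *Let $y=(e,\chi)\in\Gamma(W)$ be smooth and $G$-invariant. If $\mathcal Cy=0$, $\mathcal L^*y=0$ and $[\mathcal K,e]=0$, then $y=0$.*

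*Proof.* Integration by parts, with $\chi=d\alpha$, gives
$$[\mathcal AX,e]=\begin{cases}\int 4\iota_X\psi\wedge\alpha-\iota_X\varphi\wedge\chi,& n=7,\\[2pt]
\int\iota_X\tau\wedge\chi-3\iota_X\rho\wedge\beta-\iota_X\omega\wedge(d\beta-4\omega\wedge\alpha),& n=6.\end{cases}$$
Both expressions vanish. So $[\eta,e]=0$ for every invariant $\eta\in\ker\mathcal L$. We will find such an $\eta$ with $[\eta,e]=\|y\|_{L^2}^2$.

Define an invariant $\eta\in\Gamma(V)$ by
$$[\eta,e']=\langle e,e'\rangle_{L^2}+\langle d\alpha,d\alpha'\rangle_{L^2}\qquad\text{for all }e'\in\Gamma(V'),$$
where $\alpha'$ is the first component of $e'$. Then $[\eta,e]=\|y\|^2_{L^2}$, and
$$[\gamma,L\eta]=[\eta,L\gamma]=\langle y,\mathcal L\gamma\rangle_{L^2}=0\qquad\text{for all }\gamma\in\Gamma(V_0). \tag{4}$$
If $n=7$, then $V_0=V$. So $L\eta=0$ and we are done.

Let $n=6$. Let $c:V\to\Lambda^5\oplus\Lambda^6$ be the linearisation of the left sides of (1). It is surjective with kernel $V_0$. By (4), there is an invariant section $\nu$ such that $[\gamma,L\eta]=\langle\nu,c\gamma\rangle_{L^2}$ for all $\gamma\in\Gamma(V)$.

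Any pair $(\omega,\tau)$ near $s_0$, whether or not it satisfies (1), obeys the following identities, where $(\alpha',\beta')=E(\omega,\tau)$:
$$12\,\omega\wedge\rho=d\beta'-4\omega\wedge\alpha',\qquad 3\rho\wedge\tau-2\omega^3=d(\omega\wedge\tau)-\alpha'\wedge\tau-\omega\wedge\beta' .$$
Since $\omega\wedge\Omega$ has type $(3,2)$, we also have $\omega\wedge\tau=j(\omega\wedge\rho)$ for an endomorphism $j$ of $\Lambda^5$ depending only on $\tau$. Linearising at $s_0$ gives $c=DL$, where $D=(D_1,D_2)$ and
$$D_1e'=\tfrac1{12}(d\beta'-4\omega\wedge\alpha'),\qquad D_2e'=d(jD_1e')-\alpha'\wedge\tau-\omega\wedge\beta' .$$
We have $De=0$, because $\mathcal Cy=0$ and $\mathcal By=0$.

Define $\eta'$ by $[\eta',e']=[\eta,e']-\langle\nu,De'\rangle_{L^2}$. Then $[\eta',L\gamma]=0$ for all $\gamma\in\Gamma(V)$. Hence $L\eta'=0$ and $c\eta'=DL\eta'=0$. So $\eta'$ is an invariant element of $\ker\mathcal L$, and $[\eta',e]=\|y\|^2_{L^2}$. ∎

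## 3. Changing the circle

Let $\pi:P\to M$ be a principal circle bundle. Let a compact connected group $G$ act effectively on $P$. Assume that $G$ contains the structure circle as a central subgroup, with generator $\zeta_0$, and that the induced action on $M$ preserves $s_0$.

Let $\mathfrak z$ be the centre of the Lie algebra of $G$. Choose a $G$-invariant connection form $\theta$ with $\theta(\zeta_0)=1$. Write $d\theta=\pi^*F$ and $\mathcal H=\ker\theta$.

For $\zeta\in\mathfrak z$ near $\zeta_0$ we have $\theta(\zeta)>0$. Following [Sw], associate to an invariant form $\sigma$ on $M$ the form
$$\sigma^\zeta=\pi^*\sigma-\theta(\zeta)^{-1}\,\theta\wedge\iota_\zeta\pi^*\sigma .$$
This is the unique form on $P$ that is annihilated by $\iota_\zeta$ and agrees with $\pi^*\sigma$ on $\mathcal H$. It is invariant, hence basic for the flow of $\zeta$. Restricting its derivative to $\mathcal H$ shows that
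$$d(\sigma^\zeta)=(d_\zeta\sigma)^\zeta,\qquad d_\zeta\sigma=d\sigma-\theta(\zeta)^{-1}F\wedge\iota_{\bar\zeta}\sigma ,$$
where $\bar\zeta$ is the vector field induced on $M$. The operator $d_\zeta$ depends smoothly on $\zeta$, and $d_{\zeta_0}=d$.

An invariant structure $s$ on $M$ thus defines a structure $s^\zeta$ on each local quotient of $P$ by $\zeta$. Define $\mathcal T_\zeta$ and $\mathcal C_{\zeta,s}$ by replacing $d$ with $d_\zeta$. The local identities (2), applied to $s^\zeta$, give
$$\mathcal C_{\zeta,s}\mathcal T_\zeta(s)=0,\qquad\mathcal B_s\mathcal T_\zeta(s)=0. \tag{5}$$

Suppose that $\zeta$ generates a circle $S_\zeta$ and that $\mathcal T_\zeta(s)=0$. Then $s^\zeta$ is a $G$-invariant nearly parallel or nearly Kähler structure on the orbifold
$$M_\zeta=P/S_\zeta .$$
This orbifold is a manifold if $S_\zeta$ acts freely.

**Theorem 3.** *Let $\mathcal K$ be a deformation space. Assume one of the following.*

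*(a) $\mathcal K=0$.*

*(b) $n=7$, and the quadratic map*
$$\Xi:\mathcal K\to\mathcal K^*,\qquad \Xi(\gamma)\eta=\int\eta\wedge D^2\Theta(\gamma,\gamma),$$
*vanishes only at $0$ and has non-zero degree there.*

*Then for all $\zeta\in\mathfrak z$ near $\zeta_0$ there is a smooth $G$-invariant structure $s_\zeta$ with $\mathcal T_\zeta(s_\zeta)=0$. Moreover $s_\zeta\to s_0$ in $C^3$ as $\zeta\to\zeta_0$.*

*Proof.* All sections below are $G$-invariant. Fix the Sobolev index $m=10$.

**Step 1: a linear estimate.** By Lemma 1, $\Box=\mathcal L\mathcal L^*+\mathcal C^*\mathcal C$ is elliptic on $W$. Let $\Box^{-1}$ be its Green operator, and put
$$R=\mathcal L^*\Box^{-1}\mathrm{pr}_W:H^m(Y)\to H^{m+1}(V_0),\qquad \Pi=\mathcal LR .$$
By the Hodge decomposition, $\Pi$ is a bounded projection onto the closed subspace $\mathcal R=\mathcal L(H^{m+1}(V_0))$.

For $y=(e,\chi)$, define $\ell y=[\,\cdot\,,e]\in\mathcal K^*$. The symmetry of $L$ gives $\ell\mathcal L=0$. We claim that
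$$\|y\|_m\le C\big(\|\Pi y\|_m+\|\mathcal Cy\|_{m-1}+\|\mathcal By\|_m+|\ell y|\big). \tag{6}$$

The component of $y$ orthogonal to $W$ is controlled by $\|\mathcal By\|_m$. So we may assume that $y$ takes values in $W$. Let $h$ be its harmonic part. Since $\mathcal L^*y=\mathcal L^*\Pi y$,
$$\|y-h\|_m\le C\|\Box y\|_{m-2}\le C(\|\Pi y\|_m+\|\mathcal Cy\|_{m-1}).$$
By Lemma 2, $\ell$ is injective on the finite-dimensional space of invariant harmonic sections. Hence
$$\|h\|_m\le C|\ell h|\le C(|\ell y|+\|y-h\|_m).$$
This proves (6).

**Step 2: the projected equation.** Parametrise nearby structures by $v\in H^{m+1}(V_0)$. For $n=7$, take $s(v)=s_0+v$. For $n=6$, take $s(v)=\exp(A_v)\cdot s_0$, where $A_v\in\mathfrak{su}(3)^\perp\subset\operatorname{End}TM$ is determined by $A_v\cdot s_0=v$.

The map $(\zeta,v)\mapsto\mathcal T_\zeta(s(v))\in H^m(Y)$ is smooth. Consider the equation
$$\Pi\,\mathcal T_\zeta\big(s(\gamma+Rr)\big)=0,\qquad\gamma\in\mathcal K,\quad r\in\mathcal R .$$
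Its derivative in $r$ at $(\zeta_0,0,0)$ is the identity of $\mathcal R$. The implicit function theorem gives a smooth solution $r(\zeta,\gamma)$. Since $\mathcal L\gamma=0$, we have $r(\zeta_0,\gamma)=O(|\gamma|^2)$.

Write $s$ for the resulting structure. Put $y=\mathcal T_\zeta(s)$ and $\kappa(\zeta,\gamma)=\ell y$.

**Step 3: if $\kappa=0$, then $y=0$.** Suppose $\kappa(\zeta,\gamma)=0$. By (5) and (6),
$$\|y\|_m\le C\big(\|(\mathcal C-\mathcal C_{\zeta,s})y\|_{m-1}+\|(\mathcal B-\mathcal B_s)y\|_m\big)\le C'\big(|\zeta-\zeta_0|+\|s-s_0\|_{m+1}\big)\|y\|_m .$$
So $y=0$, provided $(\zeta,\gamma)$ is close enough to $(\zeta_0,0)$.

**Step 4: solving $\kappa=0$.** In case (a) there is nothing to solve. In case (b), Taylor expansion and $\ell\mathcal L=0$ give
$$\kappa(\zeta_0,\gamma)=-2\,\Xi(\gamma)+O(|\gamma|^3).$$
So on every sufficiently small sphere $|\gamma|=\varepsilon$, the map $\kappa(\zeta_0,\cdot)$ is nowhere zero and has non-zero degree. For fixed $\varepsilon$, the same holds for $\kappa(\zeta,\cdot)$ when $\zeta$ is near $\zeta_0$. Hence $\kappa(\zeta,\cdot)$ has a zero inside that sphere.

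Choose a zero of least norm. The resulting structures $s_\zeta$ converge to $s_0$ in $H^{m+1}$, and hence in $C^3$.

**Step 5: regularity.** Let $v=\gamma+Rr$. Since $\mathcal A^*\mathcal L^*=0$, it satisfies
$$\mathcal L^*\mathcal T_\zeta(s(v))+\mathcal A\mathcal A^*(v-\gamma)=0 .$$
This is a second-order quasilinear system with smooth data. Its symbol is close to that of $\mathcal L^*\mathcal L+\mathcal A\mathcal A^*$, which is elliptic by Lemma 1. Schauder theory shows that $v$ is smooth. ∎

The manifolds $M_\zeta$ need not be homeomorphic to $M$. We compare their geometry on the fixed manifold $P$.

**Lemma 4.** *In Theorem 3, let $n=7$ and let $G$ be a torus. Suppose $\zeta$ is close enough to $\zeta_0$ and $S_\zeta$ acts freely.*

1. *$M_\zeta$ has no more independent Killing spinors than $M$.*
2. *If $M$ has positive sectional curvature, so does $M_\zeta$.*
3. *Suppose $G$ maps onto a maximal torus of $\operatorname{Isom}(M)$, and no root of $\mathfrak{isom}(M)$ vanishes on $\zeta$. Then $\operatorname{Isom}_0(M_\zeta)$ is a torus of dimension $\dim G-1$.*

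*Proof.* Identify the pullback of $TM_\zeta$ to $P$ with $\mathcal H$. The pulled-back metric, Levi-Civita connection and curvature depend continuously on $\zeta$ and on the 2-jet of $s_\zeta$. This follows by computing in flow boxes for $\zeta$, which can be chosen to depend smoothly on $\zeta$. Statement 2 follows.

A $G_2$-structure identifies real spinors with $\mathbb R\oplus TM$. Killing spinors are the parallel sections of $\nabla_X-\frac12X\cdot$. Killing fields correspond to the parallel sections of Kostant's connection on $TM\oplus\Lambda^2$.

In either case, pulling back from $M_\zeta$ gives a $G$-invariant connection $\nabla^\zeta$ on a fixed bundle over $P$. These connections converge uniformly to the connection $\nabla^0$ pulled back from $M$. Their parallel sections are exactly the pullbacks of parallel sections.

On the $L^2$-complement of $\ker\nabla^0$ we have $\|u\|_{L^2}\le C\|\nabla^0u\|_{L^2}$. Hence the orthogonal projection $\ker\nabla^\zeta\to\ker\nabla^0$ is injective for $\zeta$ near $\zeta_0$. This proves 1.

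The projection is $G$-equivariant, so $\mathfrak{isom}(M_\zeta)$ embeds in $\mathfrak{isom}(M)$ as a $G$-module. The element $\zeta$ acts trivially on the former. Under the hypotheses of 3, its kernel on the latter is the Cartan subalgebra. Thus $\dim\mathfrak{isom}(M_\zeta)\le\dim G-1$.

Finally, the effective torus action on $P$ is generically free. So the generic $G$-orbits in $M_\zeta$ have dimension $\dim G-1$. This proves 3. ∎

## 4. The starting structures

Let $M$ be a closed simply connected 3-Sasakian 7-manifold with $b_2>0$. The quotient $\Sigma=M/Sp(1)$ is a self-dual Einstein 4-orbifold, with $\operatorname{Ric}=\lambda g_\Sigma$. Multiplying the metric on the $Sp(1)$-orbits by $1/5$ gives, after a homothety, the *squashed* nearly parallel structure. It is proper [FKMS]. Put
$$\mathcal E=\{\gamma\in\Omega^3_{27}:*d\gamma=-4\gamma\}.$$
Since $D\Theta=-*$ on $\Lambda^3_{27}$, we have $\mathcal E\subset\ker\mathcal L$.

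We use the following published results.

- **(R1)** [NS2, Theorem 1.1] The induced variation of the metric identifies $\mathcal E$ with the space of essential infinitesimal Einstein deformations of the squashed metric. A natural differential operator identifies $\ker(\Delta_\Sigma-2\lambda)$, on functions, with $\mathcal E$.
- **(R2)** [NS2, Corollary 1.5] The lowest eigenspace of the squashed Lichnerowicz Laplacian on TT tensors is spanned by $4\,\mathrm{id}_{\rm vert}-3\,\mathrm{id}_{\rm hor}$.
- **(R3)** [NS1, Theorems 1.1 and 1.2] On the Aloff–Wallach space $N(1,1)$, every non-zero $\gamma\in\mathcal E$ is obstructed to second order. That is, the functional $\eta\mapsto\int\eta\wedge D^2\Theta(\gamma,\gamma)$ is non-zero on $\mathcal E$.
- **(R4)** [MS] The homogeneous nearly Kähler metric on $\mathbb{CP}^3$ has no essential infinitesimal Einstein deformations.

In [NS1] the obstruction is written using $\Theta^{-1}$. By the chain rule and $D\Theta=-*$ on $\Lambda^3_{27}$, it agrees with the one in (R3) up to a non-zero factor.

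By (R2), isometries of the squashed metric preserve the vertical distribution. So they are isometries of the 3-Sasakian metric. The isometry algebra of both metrics is therefore
$$\mathfrak{aut}\oplus\mathfrak{sp}(1), \tag{7}$$
where $\mathfrak{aut}$ is the algebra of 3-Sasakian automorphisms [BG, Chapter 13]. Orbits of a torus in $\mathfrak{aut}$ are isotropic for all three Kähler forms of the 8-dimensional cone. Hence $\operatorname{rank}\mathfrak{aut}\le2$.

**Lemma 5.** *For a squashed structure, $\mathcal E^G$ is a deformation space. For the nearly Kähler $\mathbb{CP}^3$, the zero space is a deformation space.*

*Proof.* Structures correspond to pairs consisting of a metric and a unit real spinor $\sigma$, up to sign. The exterior derivatives of the defining forms determine the intrinsic torsion [FG, ChS]. So $\nabla_X\sigma-\frac12X\cdot\sigma$ is a linear algebraic function of $\mathcal T(s)$.

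Let $\mathcal L\gamma=0$. Along a path of structures tangent to $\gamma$, the Killing spinor equation holds up to $O(t^2)$. Hence so does $\operatorname{Ric}=(n-1)g$. The metric variation $\dot g$ is therefore an infinitesimal Einstein deformation; integrating the linearised scalar curvature equation gives the normalisation $\int\operatorname{tr}\dot g=0$. Thus $\dot g$ is the sum of a Lie derivative and an essential deformation [Be, Chapter 12].

By (R1), respectively (R4), we can subtract from $\gamma$ an element of $\mathcal E+\operatorname{im}\mathcal A$, respectively $\operatorname{im}\mathcal A$, and arrange that $\dot g=0$.

The path can now be chosen with fixed metric. Then $\dot\sigma$ is a Killing spinor orthogonal to $\sigma$. In both cases the Killing spinors with constant $\frac12$ form a line. So $\dot\sigma=0$, and hence $\gamma=0$. Averaging the resulting decomposition over $G$ proves the lemma. ∎

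## 5. Proof of Theorem A

**Proposition 6.** *Let $M$ be a closed simply connected 3-Sasakian 7-manifold with $b_2(M)=b>0$. Let $T$ be a maximal torus of its isometry group. Suppose $2\lambda$ is not an eigenvalue of $\Delta_\Sigma$ on $T$-invariant functions.*

*Then there are infinitely many homotopy types of closed simply connected proper nearly parallel $G_2$-manifolds with $b_2=b$ whose connected isometry group is a torus of dimension $\dim T$.*

*Proof.* Let $P\to M$ be a circle bundle with primitive Euler class. Then $P$ is simply connected. Since $H^1(M;\mathbb Z)=0$, the action of $T$ lifts to $P$ [HY]. Put $G=S^1\times T$. By (R1) and Lemma 5, Theorem 3(a) applies to the squashed structure.

By (7), the Lie algebra of $T$ contains a Reeb field, which is nowhere zero. Perturb it to a nowhere vanishing generator $\xi$ of a circle $S\subset T$ on which no root vanishes.

Let $m$ be a common multiple of the orders of the isotropy groups of $S$ on $M$. For positive integers $p$ coprime to $m$, put
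$$S_p=\{(u^p,u^m):|u|=1\}\subset S^1\times S .$$

This circle acts freely on $P$. Indeed, suppose $(u^p,u^m)$ fixes a point. Projecting to $M$ gives $u^{m^2}=1$. The $m$-th power $(u^{pm},1)$ also fixes the point, so $u^{pm}=1$. Hence $u^m=1$. Now $(u^p,1)$ fixes the point, so $u^p=1$, and therefore $u=1$.

The generator $\zeta_0+\frac mp\xi$ of $S_p$ tends to $\zeta_0$ as $p\to\infty$, and no root vanishes on it. By the homotopy sequence, $M_p=P/S_p$ is simply connected and $b_2(M_p)=b_2(P)+1=b$. For large $p$, Theorem 3 and Lemma 4 give the required structure on $M_p$.

It remains to distinguish the $M_p$. Let $Z$ be the Borel construction of the action of $S^1\times S$ on $P$. Let $c',c\in H^2(Z;\mathbb Z)$ correspond to the projections to $S^1$ and $S$. Up to homotopy, $M$ and $M_p$ are circle bundles over $Z$, with Euler classes $c$ and $c_p=pc-mc'$.

We have $b_3(M)=b_4(M)=0$ by [GS]. So the Gysin sequence shows that
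$$c\,\cup:H^2(Z;\mathbb Q)\to H^4(Z;\mathbb Q)$$
is an isomorphism, between spaces of dimension $b+1$. On the integral lattices modulo torsion, $\det(c_p\cup)$ is therefore a polynomial of degree $b+1$ in $p$.

Thus for large $p$ the cokernel of $c_p\cup:H^2(Z;\mathbb Z)\to H^4(Z;\mathbb Z)$ is finite, and its order tends to infinity. By the Gysin sequence, this cokernel injects into $H^4(M_p;\mathbb Z)$. Infinitely many homotopy types therefore occur. ∎

We now verify the spectral hypothesis for suitable toric 3-Sasakian manifolds.

Let $v_i=a_i(1,z_i)$, for $1\le i\le b+2$, be primitive vectors generating $\mathbb Z^2$, with $a_i>0$ and the $z_i$ distinct. They define a homomorphism $T^{b+2}\to T^2$. The 3-Sasakian quotient of $S^{4b+7}$ by its kernel is a smooth simply connected 7-manifold with $b_2=b$ [BGMR]. It has a 2-torus of automorphisms. By (7), its isometry group has rank 3 when $b\ge1$.

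The orbifold $\Sigma$ is described explicitly in [CP]; see also [CS, Introduction and §2]. On the half-plane $\{(t,z):t>0\}$, set
$$r_i=\sqrt{t^2+(z-z_i)^2},\qquad f=\sum a_ir_i,\qquad U=\frac{f_t}{tf}-\frac{|\nabla f|^2}{f^2}.$$
The principal $T^2$-orbits of $\Sigma$ are parametrised by this half-plane. Up to homothety, the metric is
$$U(dt^2+dz^2)+h_{t,z},$$
where $h_{t,z}$ is a flat metric on the orbit with area proportional to $A=t/f^2$. For $b=0$, this is the round $S^4$.

We have $f_t/t=f_{tt}+f_{zz}=\sum a_i/r_i$. It follows that $A_{tt}+A_{zz}=-6UA$. On the other hand, the trace of the Ricci tensor along the orbits is $-(A_{tt}+A_{zz})/(UA)$. So $2\lambda=6$ in this normalisation.

The law of cosines gives
$$U=\frac1{f^2}\sum_{i<j}\frac{a_ia_j(z_i-z_j)^2}{r_ir_j}. \tag{8}$$

Regard $(t,z)$ as cylindrical coordinates on $\mathbb R^3$, with Euclidean Laplacian $\nabla^2$. On invariant functions,
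$$\Delta_\Sigma u=-U^{-1}f^2\operatorname{div}(f^{-2}\nabla u).$$
Also $\nabla^2(1/f)=-2U/f$. The substitution $u=fw$ therefore gives, off the axis,
$$\Delta_\Sigma u=6u\iff-\nabla^2w=8Uw. \tag{9}$$
Up to a common constant factor,
$$\int_\Sigma u^2=\int_{\mathbb R^3}Uw^2,\qquad\int_\Sigma|du|^2=\int_{\mathbb R^3}\Big|\nabla w+w\frac{\nabla f}f\Big|^2. \tag{10}$$

**Proposition 7.** *Fix $b\ge1$, and take the vectors*
$$(N,1),\quad(N,1-N),\quad(1,1),\ (1,2),\ \dots,\ (1,b).$$
*For all large $N$, the number $2\lambda$ is not an eigenvalue of $\Delta_\Sigma$ on $T^2$-invariant functions.*

*Proof.* For $N\ge2$ these vectors are primitive and have distinct slopes. They generate $\mathbb Z^2$, because two of their determinants are the coprime numbers $N-1$ and $2N-1$.

Let $\mathcal D$ be the Hilbert space of axisymmetric $w\in L^6(\mathbb R^3)$ with $\nabla w\in L^2$, equipped with the Dirichlet inner product. For axisymmetric $U\in L^{3/2}$, define $K_U$ on $\mathcal D$ by
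$$\langle K_Uw,w'\rangle=\int Uww' .$$
The Sobolev inequality gives $\|K_U\|\le C\|U\|_{L^{3/2}}$. Approximating $U$ by bounded compactly supported functions shows that $K_U$ is compact.

Let $U_N$ be the function (8) for our vectors. It is unchanged if all the $a_i$ are divided by $N$. After doing so, $a_1=a_2=1$, the other $a_i$ tend to 0, and $(z_1,z_2)\to(0,-1)$. Moreover, $f$ is uniformly comparable to $1+|x|$, and $\nabla f$ is uniformly bounded.

Thus $U_N$ converges almost everywhere to the function $U_\infty$ associated with the two vectors $(1,0),(1,-1)$, that is, with the round $S^4$. By (8), the $U_N$ are bounded in $L^2$ on each ball and are uniformly $O(|x|^{-4})$ at infinity. Hence $U_N\to U_\infty$ in $L^{3/2}$.

We claim that $1-8K_{U_\infty}$ is invertible. Let $w$ lie in its kernel, and put $u=fw$, using the limiting $f$. By (10) and the Sobolev and Hardy inequalities, $u$ has finite $H^1$ norm on the principal part of $S^4$. By (9), it satisfies $\Delta u=6u$ there.

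The singular orbits form two 2-spheres, which have zero capacity. So $u$ is a weak solution on all of $S^4$. The eigenvalues of the unit $S^4$ are $j(j+3)=0,4,10,\dots$. Therefore $u=0$, and the Fredholm alternative proves the claim.

It follows that $1-8K_{U_N}$ is invertible for large $N$. Let $u$ be a smooth invariant function on the corresponding $\Sigma$ with $\Delta_\Sigma u=6u$, and put $w=u/f$. Then $w=O((1+|x|)^{-1})$, and (10) gives $\nabla w\in L^2$ off the axis.

The axis has zero capacity in $\mathbb R^3$. So $w\in\mathcal D$, and (9) holds weakly on $\mathbb R^3$. Thus $w=8K_{U_N}w$, and hence $w=0$. ∎

Propositions 6 and 7 prove Theorem A. ∎

## 6. Proof of Theorem B

**Existence.** Let $P=SU(3)$. Let $G$ be the 4-torus of pairs of diagonal unitary matrices with equal determinant, modulo common scalars. It acts by left and right multiplication, and its integer lattice is $\Lambda$.

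Take $\zeta_0=(0,0,0;1,1,-2)$. Then $M=N(1,1)$ is 3-Sasakian, with $\Sigma=\mathbb{CP}^2$. Its squashed metric is normal homogeneous for $SU(3)\times SO(3)$ [AS], and has positive sectional curvature by Wilking's theorem [W]. By (7), its isometry algebra is $\mathfrak{su}(3)\oplus\mathfrak{so}(3)$. The roots are $k_i-k_j$ and $\pm(l_1-l_2)$.

The $2\lambda$-eigenspace of $\mathbb{CP}^2$ consists of the trace-free Hermitian forms in unit homogeneous coordinates $x_i$. By (R1) and Lemma 5, a deformation space is
$$\mathcal K=\mathcal E^G\cong\Big\{\sum t_i|x_i|^2:\sum t_i=0\Big\}.$$

For $0\ne\gamma\in\mathcal K$, the non-zero functional in (R3) is $G$-invariant. Its restriction to $\mathcal E^G$ is therefore non-zero. So $\Xi$ vanishes only at 0.

A cyclic permutation matrix in $SU(3)$ preserves the squashed structure. It acts on $\mathcal K\cong\mathcal K^*\cong\mathbb C$ as a rotation of order 3. Every homogeneous real quadratic map $\mathbb C\to\mathbb C$ commuting with this rotation has the form $\gamma\mapsto c\,\bar\gamma^2$. Thus $\Xi$ has degree $-2$, and Theorem 3(b) applies.

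The form $Q(k)+Q(l)$ is positive definite on $\Lambda\otimes\mathbb R$. The form $Q(k)+(l_1-l_2)^2$ vanishes exactly on $\mathbb R\zeta_0$. So for small $\delta$, the inequality in Theorem B implies that a real multiple of $(k,l)$ is close to $\zeta_0$. Eschenburg spaces are simply connected. Theorem 3 and Lemma 4 now give the first two assertions.

**Density.** Order $\Lambda$ by $Q(k)+Q(l)\le R$. Any non-empty open cone contains asymptotically a positive multiple of $R^2$ such points.

The action is free exactly when
$$\gcd(k_1-l_{\sigma(1)},\,k_2-l_{\sigma(2)})=1\quad\text{for all six permutations }\sigma .$$
Each of these six pairs defines a surjection $\Lambda\to\mathbb Z^2$.

On the class $\zeta_0+6\Lambda$, no pair is divisible by 2 or by 3. A prime $p\ge5$ excludes at most the proportion $6/p^2$ of this class. The number of points at which some pair is non-zero and divisible by $p$ is $O(R^2/p^2)$, uniformly in $p$. The points at which some pair is zero number $O(R)$. So we may sum the excluded proportions over all $p$. Since
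$$6\sum_{p\ge5}p^{-2}<1,$$
the free actions in our cone have positive lower density.

**Diffeomorphism types.** Let $x$ generate $H^2(E_{k,l};\mathbb Z)\cong\mathbb Z$. By [CEZ], the group $H^4(E_{k,l};\mathbb Z)$ is cyclic and generated by $x^2$. Its order and the first Pontryagin class are
$$r=\tfrac16|Q(l)-Q(k)|,\qquad p_1=Q(k)\,x^2 .$$

Take $\delta<1/7$. Then $0\le Q(k)<r$ in our cone. So within the cone, the diffeomorphism type determines both $Q(k)$ and $Q(l)$.

Each of these is a positive definite binary form in the differences of the entries. By the divisor bound, a given diffeomorphism type occurs $O(R^\varepsilon)$ times among our parameters of size at most $R$.

There are $O(R)$ Aloff–Wallach spaces with $r\le R$. The simply connected toric 3-Sasakian 7-manifolds with $b_2=1$ are parametrised by positive integers $m_1\le m_2\le m_3$, and have $r=m_1m_2+m_2m_3+m_3m_1$ [BG, Chapter 13]. The number with $r\le R$ is at most
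$$\sum_{m_2\le\sqrt R}m_2\cdot\frac R{m_2}\le R^{3/2}.$$

So only $O(R^{3/2+\varepsilon})$ of our parameters give one of these manifolds. This is a set of density zero. ∎

## 7. Proof of Theorem C

Let $P=S^7\subset\mathbb C^4$ and $\zeta_0=(1,1,1,1)$. Give $M=\mathbb{CP}^3$ its $Sp(2)$-invariant nearly Kähler structure.

A maximal torus of $Sp(2)$ acts on $\mathbb C^4$ with weights $(a,-a,a',-a')$. Together with the Hopf circle, it generates a torus $G\subset U(4)$ with Lie algebra
$$\{w\in\mathbb R^4:w_1+w_2=w_3+w_4\}.$$
By Lemma 5, Theorem 3(a) applies. For small $\delta$, the vector $\zeta=w/w_1$ is close to $\zeta_0$. So $M_\zeta=\mathbb{CP}^3[w_1,\dots,w_4]$ is a nearly Kähler orbifold.

For $w=(p,q,p,q)$, take instead the group $G$ generated by the Hopf circle and $U(2)\subset Sp(2)$. The centre of its Lie algebra consists of the weights of this form. Theorem 3(a) then gives a $U(2)$-invariant structure.

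In both cases, the regular part of the cone has holonomy contained in $G_2$. The cone over $\mathbb{CP}^3$ has holonomy $G_2$. By analyticity, so does every small ball in it. By the Ambrose–Singer theorem, finitely many curvature endomorphisms, transported along finitely many paths in that ball, span $\mathfrak g_2$.

This spanning condition is open in the $C^2$ topology on metrics. On a fixed small transversal in the free locus of the torus action on $S^7$, the metrics of $M_\zeta$ converge in $C^2$ to that of $M$. After decreasing $\delta$, the new cones therefore have holonomy exactly $G_2$. ∎
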